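\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\POm}{\operatorname{P\Omega}}

\newtheorem{Th}{Theorem}
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{exa}[Th]{Example}
\newtheorem{Hyp}[Th]{Hypothesis}

\begin{document}

\title{On finite groups with no basic set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}%
\footnotetext{2020 \textit{Mathematics Subject Classification}: 20C20; 20C33}}

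\begin{abstract}
A conjecture of Hiss asserts that every finite group has a $p$-basic set, that
is, a set of ordinary irreducible characters whose reductions modulo $p$ form a
basis of the lattice of generalized Brauer characters. We show that this
conjecture is false for every odd prime $p$. If $q\geq 5$ is a power of $p$, an
explicit double cover of $\SO_8^+(q)\times\SO_8^+(q)$ is a counterexample. We
also construct principal blocks in which the number of ordinary irreducible
characters needed to generate the lattice exceeds its rank by an arbitrarily
large amount. Finally, we obtain finite simple groups with no basic set stable
under automorphisms.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $p$ a prime number. The set $\Irr(G)$ of ordinary
irreducible characters of $G$ is usually far better understood than the set
$\IBr_p(G)$ of irreducible Brauer characters, and much of modular representation
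theory is an attempt to describe the second in terms of the first. Write
$\widehat\chi$ for the restriction of a character $\chi$ to the $p$-regular
elements. By a theorem of Brauer, the $\widehat\chi$ with $\chi\in\Irr(G)$
generate the lattice $\Z\IBr_p(G)$. One would like to extract a basis from this
generating family.

\begin{Def}
Let $\mathfrak B$ be a union of $p$-blocks of $G$. A subset
$B\subseteq\Irr(\mathfrak B)$ is a \emph{$p$-basic set} of $\mathfrak B$ if the
family $(\widehat\chi)_{\chi\in B}$ is a $\Z$-basis of $\Z\IBr_p(\mathfrak B)$.
\end{Def}

Put $l(\mathfrak B)=|\IBr_p(\mathfrak B)|$. Then $\mathfrak B$ has a $p$-basic set
if and only if some minor of size $l(\mathfrak B)$ of its decomposition matrix is
equal to $\pm1$, and $G$ has one if and only if each of its blocks does. Basic sets
are a standard starting point for computing decomposition numbers; see
\cite{HJLP}, and \cite{Hi} for a recent instance. When the corresponding square
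matrix is unitriangular, they also label the simple modules.

The question whether every block of every finite group has a basic set was
formulated by Geck and Hiss in 1991 \cite[(1.6)]{GH}. Hiss conjectured that the
answer is positive (see the introduction of \cite{BG3}). The conjecture holds for
$p$-soluble groups by the Fong--Swan theorem \cite[X.2.1]{Fe}, for the symmetric
groups \cite[6.3.60]{JK}, and, by work of Brunat and Gramain, for the alternating
groups and for the double covers of both \cite{BG1,BG2,BG3}. For groups of Lie type
in non-defining characteristic it has been proved under various hypotheses
\cite{GH,Ge,De,Ch}, often together with unitriangularity \cite{BDT}. In the
defining characteristic, Brunat \cite{Br} treated $\operatorname{GL}_n(q)$ for
$n\leq4$. In the negative direction, Brunat, Gramain and Jacon \cite{BGJ} showed
that the alternating groups of degrees $18$ and $19$ have no \emph{unitriangular}
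$3$-basic set. These two groups do have $3$-basic sets.

\medskip
In this paper, we show that basic sets themselves need not exist. For every odd
prime $p$, we prove the following.
\begin{enumerate}[(i)]
\item For each power $q\geq5$ of $p$, an explicit central extension of
$\SO_8^+(q)\times\SO_8^+(q)$ by a group of order $2$ has no $p$-basic set
(Theorem~\ref{thm:A}).
\item For each $k\geq1$, there is a finite group with no non-trivial soluble normal
subgroup whose principal $p$-block $\mathfrak B_0$ has the following property: at
least $l(\mathfrak B_0)+k$ ordinary irreducible characters are needed to generate
$\Z\IBr_p(\mathfrak B_0)$ (Theorem~\ref{thm:B}).
\item There are finite simple groups with no $p$-basic set stable under
automorphisms (Corollary~\ref{cor:C}).
\end{enumerate}
Stable basic sets are used in \cite{Ge,BG1,BGJ} to pass from a group to a normal
subgroup, and Malle \cite[Problem 4.7]{Ma} has asked for their construction in
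groups of Lie type. The examples in (iii) show that this cannot be done in general
in the defining characteristic. Our method does not apply to $p=2$, and it does not
decide whether every quasi-simple group has a basic set.

The obstruction involves two primes. We find a block, an odd prime $\ell$ and a set
of rows of the decomposition matrix such that these rows vanish modulo $2$, while
the remaining rows do not have full rank modulo $\ell$. Every maximal minor is then
divisible by $2$ or by $\ell$. The proof requires neither the decomposition numbers
nor any machine computation.

\medskip
The paper is organized as follows. In Section~\ref{sec:fibre}, we consider a group
$H$ with an index two subgroup $N$ whose Brauer characters are all $H$-stable. We
show that, if the $H$-stable ordinary irreducible characters of $N$ fail to span
$\Z\IBr_p(N)$ modulo $\ell$, then suitable fibre products involving $H\times H$
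have no $p$-basic set. In Section~\ref{sec:orth}, we use Deligne--Lusztig
characters to derive this failure, for $H=\SO_{4d}^+(q)$, from an elementary system
of congruences. In Section~\ref{sec:cons}, we solve this system for $d=2$ and for
suitable $q$ when $d=3$, and we deduce (i), (ii) and (iii).

\section{Fibre products and index two subgroups}
\label{sec:fibre}

This section is purely Clifford theoretic. Its main result,
Theorem~\ref{thm:fibre}, turns an obstruction to stable basic sets for one group
into an obstruction to all basic sets for another.

\subsection{Setting}

Throughout the paper, $p$ is an odd prime. We refer to \cite{Na} for standard facts
on Brauer characters and blocks. We say that $\chi\in\Irr(G)$ is \emph{even} if
$\widehat\chi\in2\,\Z\IBr_p(G)$, that is, if all the entries in the row of $\chi$
in the decomposition matrix are even.

\begin{lemma}
\label{lem:twoprimes}
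Let $\mathfrak B$ be a union of $p$-blocks of a finite group, $\ell$ a prime and
$k\geq1$. Suppose that there is a surjective homomorphism
$L:\Z\IBr_p(\mathfrak B)\to\F_\ell^k$ such that every $\chi\in\Irr(\mathfrak B)$
with $L(\widehat\chi)\neq0$ is even. Then:
\begin{enumerate}[(i)]
\item Every minor of size $l(\mathfrak B)$ of the decomposition matrix of
$\mathfrak B$ is divisible by $2$ or by $\ell$.
\item If $B\subseteq\Irr(\mathfrak B)$ and $\{\widehat\chi\mid\chi\in B\}$ generates
$\Z\IBr_p(\mathfrak B)$, then $|B|\geq l(\mathfrak B)+k$.
\end{enumerate}
In particular, $\mathfrak B$ has no $p$-basic set.
\end{lemma}

\begin{proof}
Choose $l(\mathfrak B)$ rows. If one of them is even, then so is their determinant.
Otherwise they all lie in $\ker L$, which has index $\ell^k$, so their determinant
is divisible by $\ell$. This proves (i). In (ii), the members of $B$ which are not
even span $\Z\IBr_p(\mathfrak B)$ modulo $2$, so there are at least
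$l(\mathfrak B)$ of them. The images under $L$ of the even members span
$\F_\ell^k$, so there are at least $k$ of those.
\end{proof}

\begin{Hyp}
\label{hyp:H}
Let $H$ be a finite group, $\varepsilon:H\to\{\pm1\}$ a surjective homomorphism with
kernel $N$, and $\ell$ an odd prime. We assume that:
\begin{enumerate}
\item[(H1)] Every $\varphi\in\IBr_p(N)$ is $H$-stable.
\item[(H2)] There is a non-zero homomorphism $\Lambda:\Z\IBr_p(N)\to\F_\ell$ such
that $\Lambda(\widehat\eta)=0$ for every $H$-stable $\eta\in\Irr(N)$.
\end{enumerate}
\end{Hyp}

Since $H/N$ is cyclic, (H1) implies that every irreducible Brauer character of $N$
extends to $H$ \cite[Theorem 8.12]{Na}. Hence every Brauer character of $N$ extends
to a Brauer character of $H$.

\begin{Prop}
\label{prop:stable}
Assume that Hypothesis~\ref{hyp:H} holds. Then $N$ has no $H$-stable $p$-basic set,
and $H$ has no $p$-basic set stable under multiplication by $\varepsilon$.
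\end{Prop}

\begin{proof}
By (H1), two $H$-conjugate characters of $N$ have the same reduction. Each member of
an $H$-stable basic set of $N$ is thus itself $H$-stable, so that $\Lambda$
vanishes on a basis. This contradicts (H2).

As $p$ is odd, the two extensions of an element of $\IBr_p(N)$ are distinct, and
multiplication by $\varepsilon$ has no fixed point on $\IBr_p(H)$. Its trace on
$\Z\IBr_p(H)$ is therefore zero. Hence it has no fixed point on any
$\varepsilon$-stable basic set $B$ of $H$ (compare \cite[Proposition 6.1]{BG1}). The
members of $B$ then restrict to $H$-stable irreducible characters of $N$. Their
reductions generate $\Z\IBr_p(N)$, because restriction
$\Z\IBr_p(H)\to\Z\IBr_p(N)$ is surjective. This again contradicts (H2).
\end{proof}

\subsection{Constructing groups with no basic set}

Let $S$ be a finite group and $(\varepsilon_1,\varepsilon_2):S\to\{\pm1\}^2$ a
surjective homomorphism with kernel $S_0$. Recall that $\rho\in\Irr(S_0)$ is
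\emph{fully ramified} in $S$ if it is $S$-stable and
$\Ind_{S_0}^S(\rho)=2\widetilde\rho$ for some $\widetilde\rho\in\Irr(S)$.

\begin{Hyp}
\label{hyp:S}
Let $S$ and $S_0$ be as above and let $k\geq1$. We assume that there are
$\Psi_1,\ldots,\Psi_k\in\Z\Irr(S_0)$ and $\rho_1,\ldots,\rho_k\in\Irr(S_0)$ such
that:
\begin{enumerate}
\item[(S1)] Each $\Psi_i$ vanishes on the $p$-singular elements of $S_0$, and all its
irreducible constituents are fully ramified in $S$.
\item[(S2)] $\langle\rho_j,\Psi_i\rangle_{S_0}=\delta_{i,j}$ for all $i$ and $j$.
\end{enumerate}
\end{Hyp}

\begin{Th}
\label{thm:fibre}
Assume that Hypotheses~\ref{hyp:H} and~\ref{hyp:S} hold. Set
\begin{equation}
\label{eq:G}
G=\{(h_1,h_2,s)\in H\times H\times S\mid
\varepsilon(h_1)=\varepsilon_1(s),\ \varepsilon(h_2)=\varepsilon_2(s)\}
\quad\text{and}\quad M=N\times N\times S_0.
\end{equation}
Choose $\eta_0\in\Irr(N)$ with $\Lambda(\widehat\eta_0)\neq0$. Then the characters
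$$\Theta_j=\Ind_M^G(\eta_0\otimes\eta_0\otimes\rho_j)\qquad(1\leq j\leq k)$$
are irreducible, and every union $\mathfrak B$ of $p$-blocks of $G$ which contains
them satisfies the conclusions of Lemma~\ref{lem:twoprimes}. In particular, $G$ has
no $p$-basic set.
\end{Th}

\begin{proof}
Note first that $\eta_0$ exists, because $\Lambda\neq0$ and the reductions of the
ordinary irreducible characters generate $\Z\IBr_p(N)$. Note also that $M$ is the
kernel of the surjection $G\to\{\pm1\}^2$ given by
$(h_1,h_2,s)\mapsto(\varepsilon(h_1),\varepsilon(h_2))$.

By (S1), for $\rho\in\Z\Irr(S_0)$ the integer $\langle\rho,\Psi_i\rangle_{S_0}$
depends only on $\widehat\rho$. We thus have a homomorphism
$$\Lambda':\Z\IBr_p(S_0)\to\F_\ell^k,\qquad
\widehat\rho\mapsto\big(\langle\rho,\Psi_i\rangle_{S_0}\bmod\ell\big)_{1\leq i\leq k}.$$
Identify $\Z\IBr_p(M)$ with $\Z\IBr_p(N)\otimes\Z\IBr_p(N)\otimes\Z\IBr_p(S_0)$,
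and define
$$L=(\Lambda\otimes\Lambda\otimes\Lambda')\circ\Res_M^G:\Z\IBr_p(G)\to\F_\ell^k.$$

Let $\Theta\in\Irr(G)$ be such that $L(\widehat\Theta)\neq0$. Then
$\Res_M^G(\Theta)$ has an irreducible constituent $\eta\otimes\eta'\otimes\rho$ for
which $\Lambda(\widehat\eta)$, $\Lambda(\widehat{\eta'})$ and
$\Lambda'(\widehat\rho)$ are all non-zero. By (H2), neither $\eta$ nor $\eta'$ is
$H$-stable. The inertia group of $\eta\otimes\eta'\otimes\rho$ in $G$ is therefore
$M$, and
$$\Theta=\Ind_M^G(\eta\otimes\eta'\otimes\rho).$$
Moreover, $\rho$ is a constituent of some $\Psi_i$, so
$\Ind_{S_0}^S(\rho)=2\widetilde\rho$ by (S1). The projection $G\to S$ is surjective,
and $M$ is the preimage of $S_0$. Hence $\Ind_M^G(1\otimes1\otimes\rho)=2\beta$,
where $\beta$ is the inflation of $\widetilde\rho$ to $G$. On the other hand,
$\widehat\eta$ and $\widehat{\eta'}$ extend to Brauer characters of $H$, so there is
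a Brauer character $\alpha$ of $G$ with
$\Res_M^G(\alpha)=\widehat\eta\otimes\widehat{\eta'}\otimes1$. We obtain
$$\widehat\Theta
=\Ind_M^G\big(\Res_M^G(\alpha)\cdot(1\otimes1\otimes\widehat\rho)\big)
=\alpha\cdot\Ind_M^G(1\otimes1\otimes\widehat\rho)
=2\,\alpha\,\widehat\beta.$$
Thus $\Theta$ is even.

Finally, $\eta_0$ is not $H$-stable, so $\Theta_j$ is irreducible. Its restriction to
$M$ is the sum of the four $G$-conjugates of $\eta_0\otimes\eta_0\otimes\rho_j$.
They all have the same reduction, by (H1) and because $\rho_j$ is $S$-stable. Hence
$$L(\widehat\Theta_j)=4\,\Lambda(\widehat\eta_0)^2\,\Lambda'(\widehat\rho_j).$$
Since $\ell$ is odd, (S2) shows that these vectors form a basis of $\F_\ell^k$. The
restriction of $L$ to $\Z\IBr_p(\mathfrak B)$ is thus surjective, and
Lemma~\ref{lem:twoprimes} applies.
\end{proof}

We will use two choices for the group $S$.

\begin{exa}
\label{ex:D8}
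Let $S$ be the dihedral group of order $8$ and $S_0$ its centre. The non-trivial
character $\rho_1$ of $S_0$ induces to twice the irreducible character of degree $2$.
As $S_0$ has no $p$-singular element, Hypothesis~\ref{hyp:S} holds with $k=1$ and
$\Psi_1=\rho_1$. The group $G$ of~(\ref{eq:G}) is then a central extension of
$H\times H$ by a group of order $2$, in which lifts of $(h_1,1)$ and $(1,h_2)$ fail
to commute exactly when $\varepsilon(h_1)=\varepsilon(h_2)=-1$. This is the twisted
product familiar from the theory of spin characters of the symmetric groups
\cite{HH}.
\end{exa}

\begin{lemma}
\label{lem:PSL}
Let $k\geq1$ and let $Q\geq4k+7$ be a power of $p$. Let $S_0=\PSL_2(Q^2)$ and
$S=\PGL_2(Q^2)\rtimes\langle\sigma\rangle$, where $\sigma$ is the field automorphism
of order $2$. Then Hypothesis~\ref{hyp:S} holds, with characters $\rho_j$ of degree
$Q^2+1$.
\end{lemma}

\begin{proof}
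We have $S/S_0\cong\{\pm1\}^2$. Let $\kappa$ be the character of order $2$ of
$\F_{Q^2}^\times$. For a character $\lambda$ of $\F_{Q^2}^\times$ with
$\lambda^2\neq1$, let $X_\lambda$ be the principal series character of $\PGL_2(Q^2)$
attached to $\operatorname{diag}(x,y)\mapsto\lambda(x/y)$. It is irreducible of
degree $Q^2+1$, it has value $1$ on the non-trivial unipotent elements, and
$X_\lambda=X_\mu$ if and only if $\mu=\lambda^{\pm1}$. Furthermore,
$(\kappa\circ\det)X_\lambda=X_{\kappa\lambda}$ and
${}^\sigma X_\lambda=X_{\lambda^Q}$.

There are $Q-1$ characters $\lambda$ with $\lambda^{Q-1}=\kappa$, and at least $Q-3$
of them satisfy $\lambda^4\neq1$. For such a $\lambda$, we have
${}^\sigma X_\lambda=X_{\kappa\lambda}\neq X_\lambda$. The restriction $\rho$ of
$X_\lambda$ to $S_0$ is therefore irreducible and $S$-stable, and
$$\Ind_{S_0}^S(\rho)=\Ind_{\PGL_2(Q^2)}^S(X_\lambda+{}^\sigma X_\lambda)
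=2\Ind_{\PGL_2(Q^2)}^S(X_\lambda).$$
So $\rho$ is fully ramified. Only $\lambda^{\pm1}$ and $\kappa\lambda^{\pm1}$ give the
same $\rho$, and $(Q-3)/4\geq k+1$. We thus get $k+1$ distinct such characters
$\rho_0,\ldots,\rho_k$. The $p$-singular elements of $S_0$ are its non-trivial
unipotent elements, so we can take $\Psi_i=\rho_i-\rho_0$.
\end{proof}

\section{Orthogonal groups in the defining characteristic}
\label{sec:orth}

We now give a criterion for an even orthogonal group to satisfy
Hypothesis~\ref{hyp:H}. The form $\Lambda$ will be obtained by pairing Brauer
characters with a generalized character of a maximal torus which vanishes on the
non-regular elements.

\subsection{Setting}

Let $q$ be a power of $p$ and $d\geq2$. Let $\mathbf H=\SO_{4d}(\overline{\F}_p)$,
with its split Frobenius endomorphism $F$ over $\F_q$, and set
$$H=\mathbf H^F=\SO_{4d}^+(q)\quad\text{and}\quad N=\Omega_{4d}^+(q).$$
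Thus $N$ is the image of the finite spin group, and is the kernel of the spinor norm
$\varepsilon:H\to\{\pm1\}$. The $p$-regular elements of $H$ are its semisimple
elements.

Let $\mathbf T$ be an $F$-stable maximal torus of $\mathbf H$, and put
$T=\mathbf T^F$ and $W_T=N_H(\mathbf T)/T$. An element of $T$ is \emph{regular} if no
root takes the value $1$ on it. For $\theta\in\Irr(T)$, we write $R_T(\theta)$ for the
associated Deligne--Lusztig generalized character of $H$. We need the following
facts.
\begin{enumerate}
\item[(D1)] We have $H=NT$ \cite[Proposition 1.23]{DL}.
\item[(D2)] We have
$\langle R_T(\theta),R_T(\theta')\rangle_H=|\{w\in W_T\mid\theta\circ w=\theta'\}|$
\cite[Theorem 6.8]{DL}. In particular, $R_T(\theta)$ depends only on the $W_T$-orbit
of $\theta$, and it is irreducible up to sign if $\theta$ has trivial stabilizer.
\item[(D3)] We have $\varepsilon R_T(\theta)=R_T(\varepsilon\theta)$ and
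$R_T(\theta)(-1)=\theta(-1)R_T(\theta)(1)$. Both follow from the character formula
\cite[Theorem 4.2]{DL}.
\item[(D4)] If $\chi\in\Irr(H)$ and $t\in T$ is regular, then
$\chi(t)=\sum_{\theta\in\Irr(T)}\langle\chi,R_T(\theta)\rangle_H\,\theta(t)$
\cite[Corollary 7.6]{DL}.
\end{enumerate}

\begin{lemma}
\label{lem:H1}
The pair $(H,N)$ satisfies {\rm(H1)}.
\end{lemma}

\begin{proof}
A semisimple element of $N$ lies in some $F$-stable maximal torus. By (D1), it is
centralized by an element of $H\setminus N$. Hence every $p$-regular class of $N$ is
$H$-stable.
\end{proof}

We now fix $\nu\in\{q,-q\}$ and choose a particular torus. Let $C$ be the group of all
$x\in\overline{\F}_p^\times$ with $x^{\nu^d+1}=1$. It is cyclic of even order
$|\nu^d+1|$. We write $\kappa$ for its character of order $2$.

\begin{lemma}
\label{lem:torus}
There are an $F$-stable maximal torus $\mathbf T$ and an identification $T=C\times C$,
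under which $-1=(-1,-1)$, with the following properties.
\begin{enumerate}[(i)]
\item The group $W_T$ consists of the $4d^2$ maps $w_{i,j}$ and $w_{i,j}\tau$, for
$i,j\in\Z/2d\Z$ with $i+j$ even, where
$$w_{i,j}(x,y)=(x^{\nu^i},y^{\nu^j})\quad\text{and}\quad\tau(x,y)=(y,x).$$
\item If $(x,y)$ is not regular, then either $y=x^{\nu^j}$ for some $j$, or one of
$x^{\nu^j-1}$ and $y^{\nu^j-1}$ is equal to $1$ for some $0<j<2d$.
\item We have $\varepsilon(x,y)=\kappa(x)\kappa(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the diagonal torus of $\mathbf H$ with $(\overline{\F}_p^\times)^{2d}$. The
roots are the $t_i^{\pm1}t_j^{\pm1}$ with $i\neq j$, and the Weyl group $W$ is the
group of signed permutations with an even number of sign changes. Consider the
negative $d$-cycle $\gamma(t_1,\ldots,t_d)=(t_2,\ldots,t_d,t_1^{-1})$. Let
$w=(\gamma,\gamma)$ if $\nu=q$, and $w=-(\gamma,\gamma)$ if $\nu=-q$. In both cases
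$w\in W$, and we take for $\mathbf T$ a torus of type $w$. Then $T$ is identified with
the group of all $t$ such that $t^q=w(t)$, and $W_T$ with $C_W(w)$. The condition on
$t$ reads $t^\nu=(\gamma,\gamma)(t)$, that is,
$$t=(x,x^\nu,\ldots,x^{\nu^{d-1}},y,y^\nu,\ldots,y^{\nu^{d-1}})
\quad\text{with }x,y\in C.$$

The centralizer of $w$ in the group of all signed permutations is
$\langle\gamma\rangle\wr\mathfrak S_2$. The element $\gamma$ has order $2d$, has one
sign change and acts by $x\mapsto x^\nu$, while the exchange of the two halves has no
sign change. This gives (i). If $t$ is not regular, then two of the $4d$ elements
$t_i^{\pm1}$ coincide. These elements are the $x^{\nu^i}$ and the $y^{\nu^i}$ for
$0\leq i<2d$, whence (ii). Finally, the restriction of $\varepsilon$ to $T$ has order
$2$ by (D1), and it is fixed by $\tau$. The only such character of $C\times C$ is the
one in (iii).
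\end{proof}

\subsection{A system of congruences}

\begin{Hyp}
\label{hyp:A}
Let $m>1$ be an odd divisor of $\nu^d+1$, let $A=\Z/m\Z$, and let $\ell$ be a prime
not dividing $2dm$. We assume that:
\begin{enumerate}
\item[(A1)] $\nu^j-1\in A^\times$ for all $0<j<2d$.
\item[(A2)] There is a map $a:A^\times\to\Z$, not identically zero modulo $\ell$, such
that, for all $u\in A^\times$, we have $a(\nu u)=a(u)$ and
\begin{equation}
\label{eq:system}
\sum_{0\leq j<2d,\ j\neq d}(-1)^j\,a\Big(\frac{u}{1+\nu^j}\Big)\equiv0\pmod\ell.
\end{equation}
\end{enumerate}
\end{Hyp}

By (A1), $\nu$ has order $2d$ in $A^\times$, and $1+\nu^j=1-\nu^{j+d}$ is a unit for
$j\neq d$. So~(\ref{eq:system}) makes sense. Under this hypothesis, we set
$$\mathcal Y=\{(u,\nu^ju)\mid u\in A^\times,\ j\in\Z/2d\Z\}\subseteq A^2,$$
and we define $c:A^2\to\Z$ by $c(u,\nu^ju)=(-1)^ja(u)$ on $\mathcal Y$ and by $c=0$
outside $\mathcal Y$. Then
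\begin{equation}
\label{eq:anti}
c(\nu u,v)=c(u,\nu v)=-c(u,v)\quad\text{for all }(u,v)\in A^2.
\end{equation}
Let $\mu_m$ be the group of complex $m$-th roots of unity, and let
$$\mathcal Z=\{(\xi,\zeta)\in\mu_m^2\mid \xi=1,\text{ or }\zeta=1,
\text{ or }\zeta=\xi^{\nu^j}\text{ for some }j\}.$$

\begin{lemma}
\label{lem:vanish}
Assume that Hypothesis~\ref{hyp:A} holds. Then there are integers
$c'(u,v)\equiv m^2c(u,v)\pmod\ell$ such that
$$\sum_{(u,v)\in A^2}c'(u,v)\,\xi^u\zeta^v=0\quad\text{for all }(\xi,\zeta)\in\mathcal Z.$$
\end{lemma}

\begin{proof}
Put $P(\xi,\zeta)=\sum_{u,v}c(u,v)\xi^u\zeta^v$. We first show that the values of $P$
on $\mathcal Z$ lie in $\ell\,\Z[\mu_m]$. By~(\ref{eq:anti}), we have
$P(\xi^\nu,\zeta)=P(\xi,\zeta^\nu)=-P(\xi,\zeta)$. Hence
$$P(1,\zeta)=P(\xi,1)=0\quad\text{and}\quad P(\xi,\xi^{\nu^j})=(-1)^jP(\xi,\xi).$$
Now $P(\xi,\xi)=\sum_j(-1)^j\sum_{u\in A^\times}a(u)\xi^{(1+\nu^j)u}$. Separating the
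term $j=d$ and changing variables in the others, we get
$$P(\xi,\xi)=(-1)^d\sum_{u\in A^\times}a(u)
+\sum_{u\in A^\times}\xi^u\sum_{j\neq d}(-1)^j\,a\Big(\frac{u}{1+\nu^j}\Big).$$
The inner sums are divisible by $\ell$ by~(\ref{eq:system}). Adding the
congruences~(\ref{eq:system}) over all $u$, and using
$\sum_{j\neq d}(-1)^j=-(-1)^d$, we see that $\ell$ also divides $\sum_ua(u)$. This
proves the claim.

For $(u,v)\in A^2$, set
$$b(u,v)=\sum_{(\xi,\zeta)\in\mathcal Z}P(\xi,\zeta)\,\xi^{-u}\zeta^{-v}
\in\ell\,\Z[\mu_m].$$
The set $\mathcal Z$ is a union of subgroups and $P$ has integer coefficients, so the
Galois group of $\mathbb Q(\mu_m)$ permutes the terms of this sum. Therefore
$b(u,v)\in\ell\Z$. By Fourier inversion,
$\sum_{u,v}b(u,v)\xi^u\zeta^v=m^2P(\xi,\zeta)$ for $(\xi,\zeta)\in\mathcal Z$. We can
thus take $c'=m^2c-b$.
\end{proof}

\subsection{The lattice generated by the stable characters}

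The following theorem is the key step of the paper.

\begin{Th}
\label{thm:orth}
Assume that Hypothesis~\ref{hyp:A} holds. Then the pair
$(\SO_{4d}^+(q),\Omega_{4d}^+(q))$ satisfies Hypothesis~\ref{hyp:H} for the prime
$\ell$. If moreover $4$ divides $\nu^d+1$, then so does the pair
$(\operatorname{PSO}_{4d}^+(q),\POm_{4d}^+(q))$.
\end{Th}

\begin{proof}
By Lemma~\ref{lem:H1}, we only have to construct $\Lambda$. Let $T=C\times C$ be as in
Lemma~\ref{lem:torus}, and fix a surjective homomorphism $\pi:C\to\mu_m$. For
$(u,v)\in A^2$, define $\theta_{u,v}\in\Irr(T)$ by
$$\theta_{u,v}(x,y)=\pi(x)^u\,\pi(y)^v\,\kappa(y).$$
These characters are pairwise distinct. As $\nu$ is odd, Lemma~\ref{lem:torus} gives
\begin{equation}
\label{eq:action}
\theta_{u,v}\circ w_{i,j}=\theta_{\nu^iu,\nu^jv}\quad\text{and}\quad
\theta_{v,u}\circ\tau=\varepsilon\,\theta_{u,v}.
\end{equation}
Since $m$ is odd, the $2$-part of $\theta_{u,v}$ is $(x,y)\mapsto\kappa(y)$, and the
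elements $w_{i,j}\tau$ change it into $(x,y)\mapsto\kappa(x)$. Hence no $w_{i,j}\tau$
sends a character $\theta_{u,v}$ to a character $\theta_{u',v'}$.

Let $(u,v)\in\mathcal Y$, say $v=\nu^ju$. As $u$ and $v$ are units and $\nu$ has order
$2d$, the stabilizer of $\theta_{u,v}$ in $W_T$ is trivial. Moreover,
$\theta_{v,u}=\theta_{u,v}\circ w_{j,-j}$, so $\varepsilon\theta_{u,v}$ is
$W_T$-conjugate to $\theta_{u,v}$ by~(\ref{eq:action}). It follows from (D2) and (D3)
that
\begin{equation}
\label{eq:irr}
R_T(\theta_{u,v})=\pm\chi_{u,v},\quad\text{where }\chi_{u,v}\in\Irr(H)
\text{ and }\varepsilon\chi_{u,v}=\chi_{u,v}\qquad\big((u,v)\in\mathcal Y\big).
\end{equation}

Now let $c'$ be as in Lemma~\ref{lem:vanish}, and put
$$f=\sum_{(u,v)\in A^2}c'(u,v)\,\theta_{u,v}\in\Z\Irr(T).$$
If $(x,y)\in T$ is not regular, then $(\pi(x),\pi(y))\in\mathcal Z$ by
Lemma~\ref{lem:torus}(ii) and (A1). Hence $f$ vanishes on the non-regular elements of
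$T$. The order of $T$ is prime to $p$, so Brauer characters of $H$ restrict to ordinary
characters of $T$, and we get a homomorphism
$$\Lambda_H:\Z\IBr_p(H)\to\F_\ell,\qquad
\varphi\mapsto\langle\Res_T^H(\varphi),f\rangle_T\bmod\ell.$$
Let $\chi\in\Irr(H)$. By (D4), the functions $\Res_T^H(\chi)$ and
$\sum_\theta\langle\chi,R_T(\theta)\rangle_H\,\theta$ agree on the support of $f$.
Therefore
\begin{equation}
\label{eq:LambdaH}
\begin{aligned}
\langle\Res_T^H(\chi),f\rangle_T
&=\sum_{(u,v)\in A^2}c'(u,v)\,\langle\chi,R_T(\theta_{u,v})\rangle_H\\
&\equiv m^2\sum_{(u,v)\in\mathcal Y}c(u,v)\,\langle\chi,R_T(\theta_{u,v})\rangle_H
\pmod\ell.
\end{aligned}
\end{equation}
By~(\ref{eq:irr}), this shows that $\Lambda_H(\widehat\chi)=0$ whenever
$\varepsilon\chi\neq\chi$.

Choose $u\in A^\times$ with $a(u)\not\equiv0\pmod\ell$. The characters $\theta_{u',v'}$
in the $W_T$-orbit of $\theta_{u,u}$ correspond to the $2d^2$ pairs $(\nu^iu,\nu^ju)$
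with $i+j$ even. By~(\ref{eq:anti}), $c$ has the value $a(u)$ at each of these pairs.
So~(\ref{eq:LambdaH}) and (D2) give
$$\Lambda_H(\widehat\chi_{u,u})=\pm2d^2m^2a(u)\neq0\quad\text{in }\F_\ell.$$

We now set $\Lambda=\Lambda_H\circ\Ind_N^H$. If $\eta\in\Irr(N)$ is $H$-stable, then
$\Ind_N^H(\eta)=\chi+\varepsilon\chi$ for some $\chi\in\Irr(H)$ with
$\varepsilon\chi\neq\chi$, and thus $\Lambda(\widehat\eta)=0$. On the other hand,
$\chi_{u,u}$ is $\varepsilon$-stable, so $\chi_{u,u}=\Ind_N^H(\eta_0)$ for some
$\eta_0\in\Irr(N)$, and $\Lambda(\widehat\eta_0)\neq0$. This proves (H2).

Finally, $-1\in N$ by Lemma~\ref{lem:torus}(iii). If $4$ divides $|C|$, then
$\theta_{u,u}(-1)=\kappa(-1)=1$, so $-1$ lies in the kernel of $\eta_0$ by (D3). The
restriction of $\Lambda$ to $\Z\IBr_p(N/\{\pm1\})$ is then non-zero, and the pair
$(H/\{\pm1\},N/\{\pm1\})$ inherits (H1) and (H2).
\end{proof}

\section{Consequences for the existence of basic sets}
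\label{sec:cons}

It remains to solve the congruences~(\ref{eq:system}).

\subsection{The case of $\SO_8^+(q)$}

\begin{lemma}
\label{lem:d2}
Let $q\geq5$ be a power of $p$, and take $d=2$, $\nu=q$ and $m=(q^2+1)/2$. Let $e$ be
the order of the class $g$ of $1+q$ in $A^\times/\langle q\rangle$. Then $2^e-1$ has a
prime divisor $\ell$ which does not divide $m$, and Hypothesis~\ref{hyp:A} holds for
any such $\ell$.
\end{lemma}

\begin{proof}
The integer $m$ is odd and at least $13$. In $A$, we have $q^2=-1$, so the elements
$q^j-1$ for $j=1,2,3$ are $q-1$, $-2$ and $-(q+1)$. They are units, because
$(q-1)(q+1)=-2$. This is (A1). Since $(1+q)^2=2q$, the class of $2$ is $g^2$. We have
$e>1$, for otherwise $-4=(1+q)^4=1$ in $A$, and $m$ would divide $5$.

As $2^e\in\langle q\rangle$, (A1) shows that $2^e-1$ is either a unit or zero in $A$.
In the first case, any prime divisor $\ell$ of $2^e-1$ will do. In the second case,
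$q^e=(2q)^e=((1+q)^e)^2$ is a square in the cyclic group $\langle q\rangle$ of order
$4$, so that $e=2h$ is even. The class of $2^h$ is $g^e=1$. Hence $2^h$ is an element
of $\langle q\rangle$ whose square is $1$, that is, $2^h\equiv\delta\pmod m$ with
$\delta=\pm1$. In particular $h\geq2$. Then $2^h+\delta$ is a divisor of $2^e-1$ which
is greater than $1$ and congruent to $2\delta$ modulo $m$, and we take for $\ell$ one of
its prime divisors.

Now let $\ell$ be as in the statement. It is odd, so it does not divide $2dm$. We have
$1+q^3=q^3(1+q)$ in $A$. For a function $a$ on $A^\times/\langle q\rangle$, the
system~(\ref{eq:system}) therefore reads
$$a(g^{-2}u)\equiv2\,a(g^{-1}u)\pmod\ell.$$
Since $2^e\equiv1\pmod\ell$, a non-zero solution is given by $a(g^{-i})=2^i$ for
$0\leq i<e$, and $a=0$ outside $\langle g\rangle$.
\end{proof}

\begin{Th}
\label{thm:A}
Let $p$ be an odd prime and $q\geq5$ a power of $p$. Let $G$ be the double cover of
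$\SO_8^+(q)\times\SO_8^+(q)$ defined by~(\ref{eq:G}), where $\varepsilon$ is the spinor
norm and $S$ is dihedral of order $8$. Then $G$ has no $p$-basic set. More precisely, if
$\ell$ is as in Lemma~\ref{lem:d2}, then $G$ has a $p$-block such that every maximal
minor of its decomposition matrix is divisible by $2$ or by $\ell$.
\end{Th}

\begin{proof}
Hypothesis~\ref{hyp:H} holds by Lemma~\ref{lem:d2} and Theorem~\ref{thm:orth}, and
Hypothesis~\ref{hyp:S} holds with $k=1$ by Example~\ref{ex:D8}. We apply
Theorem~\ref{thm:fibre} to the block containing $\Theta_1$.
\end{proof}

\begin{exa}
Take $p=q=5$. Then $m=13$, $e=3$ and $\ell=7$, and the function $a$ is
$$\begin{array}{c|ccc}
u&\ 1,\,5,\,8,\,12\ &\ 2,\,3,\,10,\,11\ &\ 4,\,6,\,7,\,9\ \\
\hline
a(u)&1&2&4
\end{array}.$$
The system~(\ref{eq:system}) amounts to $a(u)\equiv2a(6u)\pmod7$, which can be read off
the table. The $48$ pairs in $\mathcal Y$ give six characters $\chi_{u,v}$ of
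$\SO_8^+(5)$, which split into twelve irreducible characters of $\Omega_8^+(5)$. Once
these twelve rows are deleted, the $5$-decomposition matrix of $\Omega_8^+(5)$ no longer
has full rank modulo $7$. For $p=3$, we can take $q=9$; then $m=41$, $e=5$ and $\ell=31$.
\end{exa}

\subsection{The case of principal blocks}

The group of Theorem~\ref{thm:A} has a non-trivial centre, and the block we found is not
principal. To remove both features, we use the case $d=3$ of Theorem~\ref{thm:orth}
together with Lemma~\ref{lem:PSL}.

\begin{lemma}
\label{lem:d3}
There are a power $q\equiv1\pmod4$ of $p$ and a prime $m$ such that
Hypothesis~\ref{hyp:A} holds with $d=3$, $\nu=-q$ and $\ell=5$.
\end{lemma}

\begin{proof}
Let $K=\mathbb Q(\mu_{24})$. The polynomials $X^4+3$ and $X^3-p$ are irreducible over
$\mathbb Q$ and have non-abelian Galois groups, so they have no root in $K$. As
$\sqrt{-3}\in K$, the extensions $K(\sqrt[4]{-3})$ and $K(\sqrt[3]{p})$ of $K$ are cyclic
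of degrees $2$ and $3$, and their compositum is cyclic of degree $6$. By Chebotarev's
density theorem, infinitely many primes of $K$ of degree one are inert in this
compositum. Hence there is a prime $m\equiv1\pmod{24}$, different from $p$, such that $p$
is not a cube in $A=\F_m$ and a square root of $-3$ is not a square in $\F_m$. Since $-1$
is a square, the latter holds for both square roots of $-3$.

As $p$ is not a cube, its order in $\F_m^\times$ is divisible by $3$. Choose a power
$q_0$ of $p$ which has order $3$ in $\F_m^\times$, and put $q=q_0^2$. Then
$q\equiv1\pmod4$, and $\nu=-q$ has order $6$ in $\F_m^\times$. So $m$ divides $\nu^3+1$
and (A1) holds. From $\nu^2-\nu+1=0$ in $\F_m$, we get
$$1+\nu^2=\nu,\qquad1+\nu^4=\nu^5,\qquad1+\nu^5=\nu^5(1+\nu),\qquad
\big(\nu(1+\nu)\big)^2=-3.$$
Let $a$ be the Legendre symbol modulo $m$. Since $m\equiv1\pmod{24}$, we have
$a(2)=a(\nu)=1$. The last equality above then gives $a(1+\nu)=-1$. It follows that
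$a(1+\nu^j)=(-1)^j$ for $j=0,1,2,4,5$. The left hand side of~(\ref{eq:system}) is thus
equal to $5a(u)$, and (A2) holds. Finally, $5$ does not divide $2dm=6m$.
\end{proof}

For instance, when $p=3$ we can take $q=81$ and $m=73$.

\begin{Th}
\label{thm:B}
Let $p$ be an odd prime and $k\geq1$. Let $q$ be as in Lemma~\ref{lem:d3}, and let
$Q\geq4k+7$ be a power of $p$. Then there is a finite group $G$ with a normal subgroup
$$M\cong\POm_{12}^+(q)\times\POm_{12}^+(q)\times\PSL_2(Q^2)$$
of index $4$ and with $C_G(M)=1$, whose principal $p$-block $\mathfrak B_0$ has no
$p$-basic set. Moreover, every subset of $\Irr(\mathfrak B_0)$ whose reductions generate
$\Z\IBr_p(\mathfrak B_0)$ has at least $l(\mathfrak B_0)+k$ elements.
\end{Th}

\begin{proof}
Since $4$ divides $\nu^3+1=1-q^3$, Theorem~\ref{thm:orth} shows that
$H=\operatorname{PSO}_{12}^+(q)$ and $N=\POm_{12}^+(q)$ satisfy Hypothesis~\ref{hyp:H}
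with $\ell=5$. Take $S$ as in Lemma~\ref{lem:PSL}, and define $G$ and $M$
by~(\ref{eq:G}). The groups $H$ and $S$ are almost simple with socles $N$ and $S_0$, so
$C_G(M)=1$. By Theorem~\ref{thm:fibre}, it suffices to show that
$\Theta_1,\ldots,\Theta_k$ lie in $\mathfrak B_0$.

The simple groups $N$ and $S_0$ are of Lie type in characteristic $p$. Each of them
therefore has exactly two $p$-blocks: the principal block, and the block of defect zero
formed by the Steinberg character \cite{Hu}. The character $\eta_0$ is not the Steinberg
character of $N$, because it is not $H$-stable. The character $\rho_j$ is not the
Steinberg character of $S_0$, because its degree is $Q^2+1$. Hence
$\eta_0\otimes\eta_0\otimes\rho_j$ lies in the principal block of $M$. This block is
covered by $\mathfrak B_0$, so some character in $\Irr(\mathfrak B_0)$ lies above
$\eta_0\otimes\eta_0\otimes\rho_j$ \cite[Theorem 9.4]{Na}. The only irreducible character
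of $G$ above it is $\Theta_j$, and the result follows.
\end{proof}

We conclude with the consequences for the orthogonal groups themselves.

\begin{Cor}
\label{cor:C}
Let $p$ be an odd prime.
\begin{enumerate}[(i)]
\item If $q\geq5$ is a power of $p$, then $\Omega_8^+(q)$ has no $p$-basic set stable
under automorphisms, and $\SO_8^+(q)$ has no $p$-basic set stable under multiplication by
the spinor norm.
\item If $q$ is as in Lemma~\ref{lem:d3}, then the simple group $\POm_{12}^+(q)$ has no
$p$-basic set stable under automorphisms.
\end{enumerate}
\end{Cor}

\begin{proof}
In both cases Hypothesis~\ref{hyp:H} holds, by Theorem~\ref{thm:orth} and
Lemmas~\ref{lem:d2} and~\ref{lem:d3}. We then apply Proposition~\ref{prop:stable}.
\end{proof}

\end{document}
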